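\documentclass[notitlepage]{article}

\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm, indentfirst}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\smod}{{\rm\underline{mod}}\text{-}}
\newcommand{\Homs}{{\rm\underline{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\topp}{top}
\DeclareMathOperator{\Cone}{Cone}

\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{opr}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title{On stable equivalences of selfinjective special biserial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Antipov and Zvonareva proved that an algebra stably equivalent to a connected selfinjective special biserial algebra with $\rad^2\neq 0$ is stably biserial. We show that it is special biserial, as Pogorza\l{}y originally claimed. An algebra stably equivalent to a Brauer graph algebra $A\not\simeq\kk[x]/(x^2)$ is shown to be a Brauer graph algebra derived equivalent to $A$. Both results hold for arbitrary $\kk$-linear stable equivalences and in any characteristic. We also prove that every simple-minded system over a selfinjective algebra comes from a stable equivalence of Morita type. Using this, we construct two selfinjective special biserial algebras which are stably equivalent but not derived equivalent.
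\end{abstract}

\section{Introduction}

Pogorza\l{}y claimed in \cite{Pog} that selfinjective special biserial algebras are closed under stable equivalence. His argument identified them with stably biserial algebras, which in fact form a strictly larger class \cite{AIP}. Antipov and Zvonareva \cite{AZ1} proved the weaker statement with ``stably biserial'' in the conclusion, and deduced the Auslander--Reiten conjecture for special biserial algebras. The conjecture has since been obtained for selfinjective biserial algebras \cite{SMS}. Further progress on the closure problem concerns symmetric special biserial algebras, that is, Brauer graph algebras. These are closed under derived equivalence \cite{AZ2} and were classified up to derived equivalence in \cite{OZ}. Chen, Li, Liu and Xing \cite{CLLX} proved that a \emph{symmetric} algebra stably equivalent to a Brauer graph algebra is a Brauer graph algebra, and left open whether symmetry is automatic. They also proved that Brauer graph algebras which are stably equivalent \emph{of Morita type} are derived equivalent \cite{LCLX}.

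In this paper we prove Pogorza\l{}y's claim: an algebra stably equivalent to a connected selfinjective special biserial algebra with $\rad^2\neq0$ is selfinjective special biserial (Theorem \ref{closed}). We then remove both hypotheses emphasized above: any algebra stably equivalent to a Brauer graph algebra $A\not\simeq\kk[x]/(x^2)$ is a Brauer graph algebra derived equivalent to $A$ (Theorem \ref{BGA}). This classifies Brauer graph algebras up to stable equivalence. The exceptions are necessary, since $\kk[x]/(x^2)$ is stably equivalent to a hereditary algebra. It is natural to ask whether stable equivalence implies derived equivalence for all selfinjective special biserial algebras, and we show that it does not (Theorem \ref{example}). To construct the example we solve the simple-image problem of Chan, Koenig and Liu \cite{CKL} for arbitrary selfinjective algebras (Theorem \ref{sms}). This also reduces the general Auslander--Reiten conjecture, which we do not settle, to equivalences of Morita type.

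Our main tool is the family of modules generated by the arrows. Such modules were used to study stable equivalences in \cite{Ant, CLLX}, and they appear in the cones computed in \cite[Lemma 3]{AZ1}. We transport them through the equivalence and read off a special biserial presentation of the second algebra, without passing through stably biserial algebras.

\section{Preliminaries}

The field $\kk$ is algebraically closed. Unless stated otherwise, algebras are basic, finite dimensional and have no semisimple summands, and modules are finite dimensional right modules. Paths are composed from left to right. A stable equivalence is a $\kk$-linear equivalence $\smod B\to\smod A$; it is not assumed to be triangulated.

Let $A$ be selfinjective. We represent objects of $\smod A$ by modules without projective summands. A map between such modules which factors through a projective is zero on the socle and on the top. We write $\Omega$ for the syzygy, $\nu$ for the Nakayama functor and $\tau=\Omega^2\nu$. The Serre functor of $\smod A$ is $\Omega\nu$.

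\begin{prop}[\cite{Rei}, {\cite[Section X.1]{ARS}}]\label{basic}
Let $A$ be connected and selfinjective with $\rad^2A\ne0$, and let $F:\smod B\to\smod A$ be a stable equivalence. Then $B$ is connected and selfinjective with $\rad^2B\neq0$, and on objects $F$ commutes with $\Omega$ and $\tau$, hence with $\nu$.
\end{prop}

\begin{lem}\label{cone}
In this situation $F(\Cone f)\simeq\Cone(Ff)$ for every morphism $f$.
\end{lem}

\begin{proof}
Write $f=(f',0):X'\oplus X''\to Y$ with $f'$ right minimal. Then $\Cone f=\Cone f'\oplus\Omega^{-1}X''$, and $Y\to\Cone f'$ is a left minimal weak cokernel of $f'$. Such a weak cokernel is determined up to isomorphism by the additive structure.
\end{proof}

\begin{opr}\label{sb}
An algebra is special biserial if it has a presentation $\kk Q/I$, with $I$ admissible, such that at most two arrows start and at most two arrows end at each vertex, and for each arrow $\alpha$ there is at most one arrow $\beta$ with $\alpha\beta\ne0$ and at most one arrow $\gamma$ with $\gamma\alpha\neq0$.
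\end{opr}

We encode the selfinjective ones by fractional Brauer graphs (compare \cite{LL}) with scalars.

\begin{opr}\label{datum}
A datum $(H,\iota,\rho,d,c)$ consists of a finite set $H$, an involution $\iota$ of $H$ without fixed points, a permutation $\rho$ of $H$, a function $d:H\to\ZZ_{>0}$ constant on $\rho$-orbits and a function $c:H\to\kk^*$, such that the permutation $\sigma(\alpha)=\rho^{d(\alpha)}(\alpha)$ commutes with $\iota$. We put $\varphi=\iota\rho$.
\end{opr}

Let $Q$ be the quiver whose arrows are the elements of $H$ and whose vertices are the $\iota$-orbits, where $\alpha$ goes from $s(\alpha)=\{\alpha,\iota\alpha\}$ to $e(\alpha)=s(\rho\alpha)$. Let $\Lambda$ be the completed path algebra of $Q$ modulo the relations $\alpha\varphi(\alpha)$; it is infinite dimensional. Put
$$p_\alpha=\alpha\rho(\alpha)\cdots\rho^{d(\alpha)-1}(\alpha),\qquad w=\sum_{\alpha\in H}c_\alpha p_\alpha .$$
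The element $w$ is not a zero divisor, and $aw=w\theta(a)$ for the automorphism $\theta(\alpha)=c_{\rho\alpha}c_\alpha^{-1}\sigma(\alpha)$. Define
$$A=A(H,\iota,\rho,d,c)=\Lambda/w\Lambda .$$
The module $e_{s(\alpha)}A$ has a basis consisting of the proper initial subpaths of $p_\alpha$ and $p_{\iota\alpha}$ together with $p_\alpha$, which spans its socle. So $\dim A=\sum_\alpha d(\alpha)$. Choose $\varepsilon_\alpha\in\kk^*$ with $c_\alpha\varepsilon_\alpha+c_{\iota\alpha}\varepsilon_{\iota\alpha}=0$. The functional equal to $\varepsilon_\alpha$ on $p_\alpha$ and to zero on proper subpaths is a Frobenius form, with Nakayama automorphism
\begin{equation}\label{nak}
\alpha\mapsto\varepsilon_\alpha\varepsilon_{\rho\alpha}^{-1}\sigma(\alpha).
\end{equation}

\begin{lem}\label{recognition}
Let $B$ be selfinjective. Let $H,\iota,\rho$ be as above, and let the vertices of $Q$ index a complete set of primitive orthogonal idempotents of $B$. Suppose that non-zero elements $b_\alpha\in e_{s(\alpha)}\rad(B)e_{e(\alpha)}$ satisfy
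$$\rad B=\sum_{\alpha\in H} b_\alpha B,\qquad b_\alpha b_{\varphi\alpha}=0.$$
Then $B$ is special biserial, and $\alpha\mapsto b_\alpha$ induces an isomorphism $A(H,\iota,\rho,d,c)\simeq B$ for some $d,c$. Every selfinjective special biserial algebra contains such elements.
\end{lem}

\begin{proof}
Some of the $b_\alpha$ form a basis of $\rad B/\rad^2B$, and these give a presentation as in Definition \ref{sb}. Let $d(\alpha)$ be the length of the longest non-zero product $b_\alpha b_{\rho\alpha}\cdots$. This product spans $\soc(e_{s(\alpha)}B)$. The left and right socles of $B$ coincide, so after deleting the first factor the product can be prolonged on the right. Hence $d(\rho\alpha)\geq d(\alpha)$, and $d$ is constant on $\rho$-orbits. The longest products for $\alpha$ and $\iota\alpha$ are proportional, which gives $\sigma\iota=\iota\sigma$ and the scalars $c$. The resulting surjection onto $B$ is injective on the socle, so it is bijective.

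Now let $B$ be selfinjective and presented as in Definition \ref{sb}. Every vertex has equally many incoming and outgoing arrows \cite[Lemma 2]{AZ1}. The vertices $i$ where this number is one are permuted by the Nakayama permutation. For each of them add an arrow representing a generator of $\soc(e_iB)$. Now each vertex has two incoming and two outgoing arrows, and the $2\times2$ matrix of their products has at most one non-zero entry in each row and column. So it vanishes on one of its diagonals. These diagonals define $\varphi$, and we put $\rho=\iota\varphi$.
\end{proof}

The indecomposable non-projective modules over $A=A(H,\iota,\rho,d,c)$ are the string and band modules over the string algebra $A/\soc A$ \cite{BR}. A band module is given by a band and a Jordan block with an eigenvalue $\lambda\in\kk^*$, and it is fixed by $\tau$. There are finitely many strings and bands of each length. Rescaling the arrows does not change a string module, so by \eqref{nak} the functor $\nu^{-1}$ acts on strings by applying $\sigma$ to each letter. Maximal directed substrings will be called pieces; consecutive pieces meet in a peak or in a deep.

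\section{Stable equivalences}

In this section $A=A(H,\iota,\rho,d,c)$ is connected and $\rad^2A\neq0$. The module $\alpha A$ is uniserial of length $d(\alpha)$, and
$$\Omega(\alpha A)\simeq\varphi(\alpha)A,\qquad \nu^{-1}(\alpha A)\simeq\sigma(\alpha)A .$$
These modules are pairwise non-isomorphic. Indeed, for $d(\alpha)>1$ the string of $\alpha A$ determines $\alpha$, and two arrows with $d=1$ and a common end would give a projective module of length two, which forces $\rad^2A=0$. Since $\alpha A$ has injective hull $e_{s(\alpha)}A$, we have
\begin{equation}\label{homology}
\Homs(\alpha A,X)=\{x\in Xe_{e(\alpha)}\mid x\varphi(\alpha)=0\}/X\alpha .
\end{equation}
Denote the dimension of this space by $h_\alpha(X)$. The \emph{ends} of $X$ are the arrows $\alpha$, each counted $h_\alpha(X)$ times.

\begin{lem}\label{ends}
A string module has exactly two ends. If $H$ is coloured in two colours so that both $\iota$ and $\varphi$ change the colour, then the two ends have different colours.
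\end{lem}

\begin{proof}
Give each standard basis vector at a vertex $s(\gamma)$ two slots, labelled by the arrows $\varphi^{-1}\gamma$ and $\varphi^{-1}\iota\gamma$ ending there. Say that a letter $\gamma$ of the string, joining $x$ to $x\gamma$, fills the slot $\gamma$ of $x\gamma$ and the slot $\varphi^{-1}\gamma$ of $x$. By the definition of a string no slot is filled twice. By \eqref{homology} the ends are the labels of the empty slots. A string with $l$ letters has $2l+2$ slots, so two are empty. Each vector has one slot of each colour, and each letter fills one slot of each colour.
\end{proof}

The next lemma is a version of the computation of the cone of $X\to\tau^{-1}X$ in \cite{AZ1}. We prove it using the description of lattices over B\"ackstr\"om orders \cite{RiRo}, which we recall in our case.

\begin{lem}[compare to Lemma 3 \cite{AZ1}]\label{triangle}
For a string module $X$ with ends $\alpha,\beta$ there is a triangle
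$$\nu^{-1}X\to\varphi(\alpha)A\oplus\varphi(\beta)A\to\Omega X\to\Omega^{-1}\nu^{-1}X .$$
\end{lem}

\begin{proof}
Let $P\to X$ be a projective cover over $\Lambda$, with kernel $N$. We first show that $N$ is a direct sum of a projective module and of modules $\gamma\Lambda$, $\gamma\in H$.

Let $\Gamma$ be the completed path algebra of the disjoint union of the cycles of $\rho$, and let $f_\gamma$ be its idempotent at the start of $\gamma$. It is noetherian and hereditary, and it contains $\Lambda$, with $e_{s(\gamma)}=f_\gamma+f_{\iota\gamma}$ and $J:=\rad\Lambda=\rad\Gamma$. The module $N\Gamma\subseteq P\Gamma$ is projective over $\Gamma$, with radical $NJ$. Put $V=N/NJ\subseteq W=N\Gamma/NJ$. The subspace $Ve_{s(\gamma)}\subseteq Wf_\gamma\oplus Wf_{\iota\gamma}$ projects onto both summands. Choose bases of its intersections with the two summands and extend their union to a basis. The non-zero components of the chosen vectors form a basis of $W$. Lifting them we decompose $N\Gamma$ into indecomposable projectives. Its submodule $N$, the preimage of $V$, decomposes accordingly: a vector with one non-zero component gives a summand $f_\gamma\Gamma\simeq\rho^{-1}(\gamma)\Lambda$, and a vector with two gives $e_{s(\gamma)}\Lambda$.

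For any $\Lambda$-module $Y$, right multiplications by $\ldots,\delta,\varphi\delta,\varphi^2\delta,\ldots$ form a complex, and the right hand side of \eqref{homology} defines $h_\delta(Y)$ as the dimension of its homology. These complexes are exact for $Y=\Lambda$, while $h_\delta(\gamma\Lambda)$ is $1$ for $\delta=\gamma$ and $0$ otherwise. The long exact sequence gives $h_{\varphi\delta}(N)=h_\delta(X)$. So the non-projective part of $N$ is $\varphi(\alpha)\Lambda\oplus\varphi(\beta)\Lambda$.

Since $Pw\subseteq N$, we have an exact sequence of $A$-modules
$$0\to Pw/Nw\to N/Nw\to N/Pw\to0 .$$
Its last term is $\Omega X$. Its first term is $X$ twisted by $\theta$, that is, the string module $\nu^{-1}X$. It remains to note that $\gamma\Lambda/\gamma\Lambda w\simeq\gamma A$.
\end{proof}

\begin{thm}[compare to Theorem 1 \cite{AZ1}]\label{closed}
Let $A$ be a connected selfinjective special biserial algebra with $\rad^2A\ne0$, and let $F:\smod B\to\smod A$ be a stable equivalence. Then $B$ is selfinjective special biserial.

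More precisely, if $A=A(H,\iota,\rho,d,c)$, then $B\simeq A(H,\iota',\rho',d',c')$ for a datum with the same $H$, $\varphi$ and $\sigma$, and $F(\alpha B)\simeq\alpha A$ for all $\alpha\in H$. For every simple $B$-module $S$ the module $FS$ is a string module, and if $\alpha,\beta$ are its ends, then $\iota'$ exchanges $\varphi\alpha$ and $\varphi\beta$.
\end{thm}

\begin{proof}
By Proposition \ref{basic}, $B$ is connected and selfinjective. Put $K_\gamma=F^{-1}(\gamma A)$, so that $\Omega K_\gamma\simeq K_{\varphi\gamma}$. Let $S$ be a simple $B$-module with projective cover $P$. If $FS$ were a band module, then $\tau S\simeq S$. This happens only for a local Nakayama algebra $B$ \cite[Proposition 2]{AZ1}, in which case $A$ has finite type and has no bands. So $FS$ is a string module. Let $\alpha,\beta$ be its ends.

By Lemmas \ref{cone} and \ref{triangle} there is a map $f$ from $\nu^{-1}S=\soc P$ to $K_{\varphi\alpha}\oplus K_{\varphi\beta}$ with cone $\Omega S=\rad P$. Since $\rad P$ is indecomposable, $f\neq0$, so $f$ is injective. Its cokernel has no projective summands, and we obtain an exact sequence
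$$0\to\soc P\xrightarrow{f}K_{\varphi\alpha}\oplus K_{\varphi\beta}\to\rad P\to0 .$$
If both components of $f$ are non-zero, then both summands embed in $\rad P$. If one component is zero, then the summands are isomorphic to $\rad P$ and $\soc P$. In either case there are submodules $L_{\varphi\alpha}\simeq K_{\varphi\alpha}$ and $L_{\varphi\beta}\simeq K_{\varphi\beta}$ of $P$ with
\begin{equation}\label{sum}
L_{\varphi\alpha}+L_{\varphi\beta}=\rad P .
\end{equation}
In particular, $K_\alpha\simeq\Omega^{-1}L_{\varphi\alpha}=P/L_{\varphi\alpha}$ has top $S$, and so does $K_\beta$.

The multiplicity of $S$ in $\topp K_\gamma$ equals $h_\gamma(FS)$. Every $K_\gamma$ has a non-zero top, so every $\gamma$ is an end of some $FS$. Then $\topp K_\gamma=S$, so this $S$ is unique and $h_\gamma(FS)=1$. Thus the pairs $\{\varphi\alpha,\varphi\beta\}$ are the orbits of an involution $\iota'$ without fixed points. Put $\rho'=\iota'\varphi$. The vertices of the quiver of $(H,\iota',\rho')$ correspond to the simple $B$-modules, and in this quiver
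$$L_\gamma\subseteq e_{s(\gamma)}B,\qquad L_{\varphi\gamma}\subseteq e_{e(\gamma)}B,\qquad e_{e(\gamma)}B/L_{\varphi\gamma}\simeq L_\gamma .$$
For each $\gamma$ choose such an isomorphism, and let $b_\gamma\in L_\gamma$ be the image of $e_{e(\gamma)}$. Then $b_\gamma B=L_\gamma$ and $b_\gamma L_{\varphi\gamma}=0$. Hence $b_\gamma b_{\varphi\gamma}=0$, and $\rad B=\sum b_\gamma B$ by \eqref{sum}. So Lemma \ref{recognition} applies. The permutation $\sigma$ is the same for both data, since it describes the action of $\nu^{-1}$ on the pairwise non-isomorphic modules $K_\gamma$.
\end{proof}

An algebra derived equivalent to a selfinjective algebra is selfinjective \cite{Al}, and the two are stably equivalent of Morita type \cite{Ric1}. Selfinjective algebras with $\rad^2=0$ are Nakayama algebras, and by Proposition \ref{basic} they are closed under derived equivalence. We obtain the following.

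\begin{cor}
The class of selfinjective special biserial algebras is closed under derived equivalence.
\end{cor}

\section{Simple-minded systems and the Auslander--Reiten conjecture}

In this section $A$ is an arbitrary selfinjective algebra.

\begin{opr}[\cite{KL, CKL}]
Modules $X_1,\dots,X_n$ form a simple-minded system if $\Homs(X_i,X_j)$ is $\kk$ for $i=j$ and zero otherwise, and their closure under extensions in the triangulated category $\smod A$ is the whole category.
\end{opr}

The simple-image problem asks whether such a system is always the image of the simple modules under a stable equivalence. It was solved for algebras of finite type in \cite{CKL}; see \cite{RR} for the related reconstruction problem. We use Laudal's noncommutative deformations. Let $R=\kk^n\oplus\rad R$ be a finite dimensional algebra, possibly with semisimple summands. A deformation of $X=\bigoplus X_i$ over $R$ is an $R$-$A$-bimodule $M$, projective over $R$, with an isomorphism $\kk^n\otimes_RM\simeq X$.

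\begin{prop}[\cite{Lau}]\label{hull}
There are a complete algebra $\hat R=\kk^n\oplus\mathfrak m$, with all $\hat R/\mathfrak m^j$ finite dimensional, and compatible deformations $M_j$ over $\hat R/\mathfrak m^j$ with the following properties. Let $\mathcal A$ be the category of finite dimensional $\hat R$-modules annihilated by a power of $\mathfrak m$, let $S_i$ be its simple objects, and put $\Phi N=N\otimes_{\hat R}M_j$ for $j\gg0$.

(1) The exact functor $\Phi$ induces bijections $\Ext^1_{\mathcal A}(S_i,S_j)\to\Ext^1_A(X_i,X_j)$.

(2) Let $R'\to R$ be a surjection, and let $M'$ be a deformation over $R'$ such that $R\otimes_{R'}M'$ is induced by a homomorphism $\hat R\to R$. Then, up to isomorphism, $M'$ is induced by a lift $\hat R\to R'$ of this homomorphism.
\end{prop}

\begin{lem}\label{lift}
Let $N\in\mathcal A$, and let $0\to X_i\to E\to\Phi N\to0$ be an exact sequence of $A$-modules. Then $E\simeq\Phi N'$ for some exact sequence $0\to S_i\to N'\to N\to0$ in $\mathcal A$.
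\end{lem}

\begin{proof}
Choose $R=\hat R/\mathfrak m^j$ acting on $N$, and put $M=M_j$. Let $I$ be the $R$-bimodule $\Hom_\kk(N,S_i)$, and let $R'=R\oplus I$ with $I^2=0$. Then $N'=N\oplus S_i$ is an $R'$-module under $(x,y)(r,f)=(xr,f(x)+yr)$.

Let $M'$ consist of the pairs $(g,m)\in\Hom_\kk(N,E)\times M$ such that $g(x)$ lifts $x\otimes m$ for all $x\in N$. It is an extension of $R$-$A$-bimodules
$$0\to I\otimes_RM=\Hom_\kk(N,X_i)\to M'\to M\to0 .$$
Let $f\in I$ act by $f(g,m)=(f\otimes m,0)$. The sequence splits over $R$, so $M'\simeq R'\otimes_RM$ as a left module, and $M'$ is a deformation over $R'$ lifting $M$. By Proposition \ref{hull}(2) we can regard $N'$ as an object of $\mathcal A$, an extension of $N$ by $S_i$, with $\Phi N'\simeq N'\otimes_{R'}M'$. The formula $(x,y)\otimes(g,m)\mapsto g(x)+y\otimes m$ defines a homomorphism $N'\otimes_{R'}M'\to E$. It induces the identity on $X_i$ and on $\Phi N$, so it is bijective.
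\end{proof}

\begin{thm}\label{sms}
Let $X_1,\dots,X_n$ be a simple-minded system over a selfinjective algebra $A$. Then there are a selfinjective algebra $B$ and a stable equivalence of Morita type $\smod B\to\smod A$ sending the simple $B$-modules to $X_1,\dots,X_n$.
\end{thm}

\begin{proof}
For all $N,N'\in\mathcal A$ we claim that

(a) $\Hom_{\mathcal A}(N,N')\to\Homs(\Phi N,\Phi N')$ is surjective;

(b) $\Ext^1_{\mathcal A}(N,N')\to\Ext^1_A(\Phi N,\Phi N')$ is injective.

\noindent Both statements hold for simple modules. Given a short exact sequence in either variable, compare its six-term sequence of $\Hom$ and $\Ext^1$ with the long exact sequence in $\smod A$. By the four lemma, (a) and (b) for the outer terms imply (a) and (b) for the middle term. The claim follows by induction on length.

By the octahedral axiom every object of $\smod A$ is obtained from $0$ in finitely many steps, each replacing $Y$ by the middle term of an exact sequence $0\to X_i\to E\to Y\to0$. By Lemma \ref{lift} every object is therefore stably isomorphic to some $\Phi N$. Applying this to $\Omega^{-1}X_i$, we get an exact sequence $0\to X_i\to E\to\Phi N\to0$ with $E$ projective. By the same lemma there is $I_i\in\mathcal A$ containing $S_i$ with $\Phi I_i$ projective.

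By (b), the module $I=\bigoplus I_i$ is both injective and projective in $\mathcal A$. It contains all simple objects, so every $\hat R/\mathfrak m^j$ embeds in a sum of copies of $I$. A power of $\mathfrak m$ annihilating $I$ is thus zero. So $B=\hat R$ is finite dimensional. It has a projective injective cogenerator $I$, hence it is selfinjective, and $\Phi$ sends projective modules to projective modules.

The induced functor $\smod B\to\smod A$ is dense, and it is full by (a). It is faithful by (b), since $\Homs(N,N')=\Ext^1_B(\Omega^{-1}N,N')$. Finally, a stable equivalence between selfinjective algebras induced by an exact functor is of Morita type \cite[Theorem 3.2]{Ric2}.
\end{proof}

The Auslander--Reiten conjecture asserts that stably equivalent algebras have equally many non-projective simple modules.

\begin{cor}
The Auslander--Reiten conjecture holds over $\kk$ if and only if it holds for stable equivalences of Morita type between selfinjective $\kk$-algebras.
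\end{cor}

\begin{proof}
By \cite{MV} it suffices to treat selfinjective algebras. Any stable equivalence between them sends the simple modules to a simple-minded system \cite[Theorem 3.2]{KL}, and Theorem \ref{sms} applies to this system.
\end{proof}

\section{Symmetric special biserial algebras}

A connected datum with $\sigma=1$ defines a Brauer graph with half-edges $H$. Its vertices, edges and faces are the orbits of $\rho$, $\iota$ and $\varphi$. The perimeter of a face is its cardinality, and the multiplicity of a vertex $v\ni\alpha$ is $m(v)=d(\alpha)/|v|$. The Brauer graph algebra of this graph is $A(H,\iota,\rho,d,c)$ with $c_{\iota\alpha}=-c_\alpha$. It is symmetric.

\begin{prop}[Theorem A \cite{OZ}]\label{OZ}
Two non-local Brauer graph algebras are derived equivalent if and only if their graphs have the same numbers of vertices, edges and faces, the same multisets of multiplicities and of perimeters, and either both or neither of the graphs is bipartite.
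\end{prop}

We need the syzygies of band modules for $\sigma=1$ and arbitrary $c$. Consider cyclic sequences $W=(\alpha_i,a_i)_{i\in\ZZ/2r}$ having no shorter even period, with
$$0<a_i<d(\alpha_i),\qquad\alpha_{i+1}=\iota\rho^{a_i}(\alpha_i).$$
Such a sequence describes a closed walk of length $2r$ in the graph. Write $p_{\alpha_i}=u_iv_i$, where $u_i$ has length $a_i$. Then $v_iu_i=p_{\iota\alpha_{i+1}}$ and $u_iu_{i+1}=v_{i+1}v_i=0$. The bands are exactly the words $u_0v_1^{-1}u_2v_3^{-1}\cdots$. The band module $M(W,\lambda)$ has generators $g_i$ at the vertices $s(\alpha_i)$ for even $i$, and relations
$$g_{i-1}u_{i-1}=x_i\,g_{i+1}v_i\quad(i\text{ odd}),\qquad\prod x_i=\lambda .$$
For a larger Jordan block one of the scalars $x_i$ is replaced by that block. Isomorphisms between these modules come from even shifts of $W$, which preserve $\lambda$, and from inverting the band, which inverts $\lambda$.

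Put $\chi(\alpha)=c_\alpha/c_{\iota\alpha}$. The syzygy is generated by the elements $g_i'=g_{i-1}u_{i-1}-x_ig_{i+1}v_i$ of the projective cover. For even $j$ we have
$$g'_{j-1}u_{j-1}=-x_{j-1}\,g_jp_{\iota\alpha_j}=x_{j-1}\chi(\alpha_j)\,g_jp_{\alpha_j}=x_{j-1}\chi(\alpha_j)\,g'_{j+1}v_j .$$
These are the relations of a band module for the shifted sequence $W[1]$. The lengths of the two bands add up to $\sum_i d(\alpha_i)$, the dimension of the projective cover. Hence
\begin{equation}\label{omega}
\Omega M(W,\lambda)\simeq M\Big(W[1],\ \lambda\prod_{j\text{ even}}\chi(\alpha_j)\Big),
\end{equation}
and the same holds for every size of the Jordan block.

For the next two lemmas let $A=A(H,\iota,\rho,d,c)\not\simeq\kk[x]/(x^2)$ be a Brauer graph algebra, and let $F$ and $B=A(H,\iota',\rho',d',c')$ be as in Theorem \ref{closed}. Both data have $\sigma=1$. Denote their Brauer graphs by $\Gamma_A$ and $\Gamma_B$.

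\begin{lem}\label{symmetric}
The algebra $B$ is the Brauer graph algebra of $\Gamma_B$.
\end{lem}

\begin{proof}
View a half-edge as an oriented edge. Then $\chi'(\alpha)=c'_\alpha/c'_{\iota'\alpha}$ defines a character $\chi':\pi_1(\Gamma_B)\to\kk^*$. We claim that it equals the sign character $(-1)^{\rm length}$.

Since $A$ is symmetric, Proposition \ref{basic} gives $\Omega^2M\simeq\tau M\simeq M$ for every band module $M$ over $B$. Applying \eqref{omega} twice, we see that $\chi'$ is trivial on the walk of every band. A closed walk of even length is freely homotopic to a constant walk or to one without backtracking, and the latter is a power of the walk of a band. So $\chi'$ is trivial on all closed walks of even length.

Suppose the claim fails. Then $\chi'$ is trivial, ${\rm char}\,\kk\ne2$, and $\Gamma_B$ has a cycle of odd length. Going twice around this cycle we get a sequence $W$ for which $W[1]$ is an even shift of $W$. The product in \eqref{omega} is the value of $\chi'$ on the cycle, so $\Omega M(W,\lambda)\simeq M(W,\lambda)$ for all $\lambda$. The modules $FM(W,\lambda)$ have bounded dimension, because
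$$\dim\topp FM=\dim\Homs(M,F^{-1}(A/\rad A)).$$
Hence over $A$ there are a sequence $W'$, of length $2r$, and a size of Jordan block such that $\Omega M(W',\mu)\simeq M(W',\mu)$ for infinitely many $\mu$. Over $A$ the product in \eqref{omega} is $(-1)^r$. An isomorphism inverting the band requires $\mu^2=(-1)^r$, so $W'[1]$ must be an even shift of $W'$, and $\mu=(-1)^r\mu$. But then the least period of $W'$ is odd, hence equal to $r$, and $\mu=-\mu$. This contradiction proves the claim.

Thus $-\chi'$ is a coboundary: there is $t:H\to\kk^*$, constant on the vertices, with $t(\alpha)c'_\alpha=-t(\iota'\alpha)c'_{\iota'\alpha}$. Multiplying one arrow of each vertex $v$ by an $m(v)$-th root of $t(v)^{-1}$ replaces $c'$ by $tc'$.
\end{proof}

To recover the multiplicities we use coverings. A covering of a Brauer graph, with group $G$, is a free $G$-set $\tilde H$ with $\tilde H/G=H$, together with equivariant lifts of $\iota$ and $\rho$ which generate a transitive action and satisfy $\iota^2=1$ and $\rho^{d(\alpha)}\alpha=\alpha$. Form a $2$-complex with vertex set $H$, with an edge for each pair $\{\alpha,\iota\alpha\}$ and edges $\alpha\to\rho\alpha$, and with a cell attached along the $m(v)$-th power of each $\rho$-cycle $v$. Our coverings are its connected Galois coverings. So the possible groups $G$ are the quotients of its fundamental group
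$$\pi(\Gamma)=\mathbb F_{E-V+1}*\ZZ/m(v_1)*\cdots*\ZZ/m(v_V).$$
Here $V$ and $E$ are the numbers of vertices and edges of the Brauer graph $\Gamma$, and $\mathbb F_l$ is the free group of rank $l$.

\begin{lem}\label{group}
The groups $\pi(\Gamma_A)$ and $\pi(\Gamma_B)$ are isomorphic.
\end{lem}

\begin{proof}
Let $\tilde H$ be the covering of $\Gamma_A$ with group $G=\pi(\Gamma_A)$. It defines a locally bounded symmetric algebra $\tilde A$, a Galois covering of $A$. The push-down functor $M\mapsto\bar M$ is exact, preserves projectives and satisfies $\Homs(\bar M,\bar N)=\bigoplus_{g\in G}\Homs(M,gN)$. Strings lift to $\tilde A$, and ends of $\tilde A$-modules are defined as before.

Let $\mathcal X$ be the set of all lifts of the strings $FS$, for simple $S$. By the formula for $\Homs$, every non-zero stable map between members of $\mathcal X$ is invertible, and each $\alpha\in\tilde H$ is an end of exactly one member, with multiplicity one. So the rule of Theorem \ref{closed} defines equivariant lifts of $\iota'$ and $\rho'=\iota'\varphi$ to $\tilde H$. We shall check that they form a covering of $\Gamma_B$.

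Write $M^B=F^{-1}\bar M$. For $M\neq0$ in $\smod\tilde A$ there is a non-zero map $M\to Z$ with $Z\in\mathcal X$. Complete it to a triangle $M'\to M\to Z$. By Lemma \ref{cone}, $(M')^B$ is a maximal submodule of $M^B$. We have exact sequences
\begin{equation}\label{les}
\cdots\to\Homs(\alpha\tilde A,M')\to\Homs(\alpha\tilde A,M)\to\Homs(\alpha\tilde A,Z)\to\Homs(\varphi(\alpha)\tilde A,M')\to\cdots
\end{equation}

\emph{Transitivity.} Let $O\subseteq\tilde H$ be an orbit of $\langle\iota',\varphi\rangle$. Every member of $\mathcal X$ has an even number of ends in $O$. By \eqref{les} and induction on the length of $M^B$, so does every $M$. The simple $\tilde A$-modules have ends $\varphi^{-1}\gamma$, $\varphi^{-1}\iota\gamma$. Hence $O$ is stable under $\iota$, and $O=\tilde H$.

\emph{The relation for $\rho'$.} Fix $\gamma\in\tilde H$, and put $l=d'(\gamma)$ and $\alpha=\varphi^{-1}\gamma$. Starting from $M_0=\gamma\tilde A$, form triangles $M_{j+1}\to M_j\to Z_j$ as above for $0\le j\le l-2$. The module $M_j^B$ is a uniserial string module of length $l-j$. So $M_{l-1}\in\mathcal X$, and each $M_j$ has two ends by Lemma \ref{ends} for $B$. The ends of $M_0$ are $\alpha$ and $\gamma$.

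Take a non-zero map $Y\to M_0$ with $Y\in\mathcal X$. It lifts successively to all $M_j$, since a non-zero composite $Y\to M_j\to Z_j$ would split off a simple summand of $M_j^B$. As $M_0=\Omega(\alpha\tilde A)$, Serre duality provides a map $\alpha\tilde A\to Y$ whose composite with $Y\to M_0$ is non-zero. Therefore each map $\Homs(\alpha\tilde A,M_{j+1})\to\Homs(\alpha\tilde A,M_j)$ is non-zero.

Summing \eqref{les} over $\tilde H$, we get an exact triangle of two-dimensional spaces, so each of its three maps has rank one. Suppose the ends of $M_j$ are $\alpha,\beta$. The image of the first map lies in the component of $\alpha$. Hence $Z_j$ has ends $\beta,\beta'$ for some $\beta'$, and $M_{j+1}$ has ends $\alpha$ and $\varphi\beta'=\iota'\varphi\beta=\rho'\beta$. By induction, $M_{l-1}\in\mathcal X$ has ends $\alpha$ and $(\rho')^{l-1}\gamma$. By the definition of $\iota'$ this means that $(\rho')^l\gamma=\varphi\alpha=\gamma$.

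Thus $\pi(\Gamma_A)$ is a quotient of $\pi(\Gamma_B)$. By Lemma \ref{symmetric} we may exchange $A$ and $B$. Theorem \ref{closed} applied to $F^{-1}$ returns $\Gamma_A$, since $\iota$ and $d$ are determined by the tops and lengths of the modules $\alpha A$. So each group is a quotient of the other. They are finitely generated and residually finite, hence Hopfian, and therefore isomorphic.
\end{proof}

\begin{thm}[compare to \cite{CLLX, LCLX}]\label{BGA}
Let $A\not\simeq\kk[x]/(x^2)$ be a Brauer graph algebra. Every algebra $B$ stably equivalent to $A$ is a Brauer graph algebra derived equivalent to $A$. In particular, two Brauer graph algebras are stably equivalent if and only if they are derived equivalent.
\end{thm}

\begin{proof}
By Lemma \ref{symmetric}, $B$ is the Brauer graph algebra of $\Gamma_B$. The graphs share $H$ and $\varphi$, so they have the same numbers of edges and faces and the same perimeters. The abelianization of $\pi(\Gamma)$ has rank $E-V+1$. The multiplicities greater than one are the orders of the non-trivial maximal finite subgroups, taken up to conjugacy. By Lemma \ref{group} the graphs have the same number of vertices and the same multiplicities.

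A Brauer graph is bipartite exactly when $H$ has a colouring as in Lemma \ref{ends}. By that lemma and the description of $\iota'$, such a colouring for $\Gamma_A$ is also one for $\Gamma_B$. The converse follows by exchanging $A$ and $B$. If there is more than one edge, Proposition \ref{OZ} applies. A Brauer graph with one edge is determined by its multiset of multiplicities, so in that case $A\simeq B$.

For the last assertion, derived equivalence implies stable equivalence \cite{Ric1}, and by Proposition \ref{basic} no other Brauer graph algebra is stably equivalent to $\kk[x]/(x^2)$.
\end{proof}

\section{Non-symmetric special biserial algebras}

We now show that derived equivalence cannot be added to the conclusion of Theorem \ref{closed}. The stable equivalence below is modelled on the exotic endotrivial modules over dihedral $2$-groups (see \cite{Dug}). The obstruction to a derived equivalence is suggested by the winding number invariant of line fields in genus one \cite{LP}.

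Let $H=\ZZ/12$ and $\rho(h)=h+1$, and write $\alpha_h$ for the arrow $h$. The involutions
$$\iota_0(h)=h+6,\qquad\iota_1=(0\ 2)(4\ 6)(8\ 10)(1\ 7)(3\ 9)(5\ 11)$$
commute with $\rho^4$. Put
$$A=A(H,\iota_0,\rho,8,1),\qquad\bar A=A(H,\iota_0,\rho,4,1).$$
Their common quiver has vertices $\ZZ/6$ and arrows $\alpha_h,\alpha_{h+6}:h\to h+1$, and $\varphi(h)=h+7$.

\begin{lem}\label{stable}
For some $c$, the algebra $B=A(H,\iota_1,\rho,8,c)$ is stably equivalent of Morita type to $A$.
\end{lem}

\begin{proof}
Let $[h,j]$ be the uniserial $A$-module of length $j$ with top $S_h$ given by the string $\alpha_h\cdots\alpha_{h+j-2}$. Its ends are $h-1$ and $h+j+4$. Put $U_h=[h,5]$ and
$$\mathcal X=\{S_0,S_2,S_4,U_1,U_5,U_9\}.$$
The tops and socles of $U_1,U_5,U_9$ lie at odd vertices. Up to scalars, the only non-zero non-invertible maps within $\mathcal X$ are the maps $U_{h+4}\to\soc U_h$. Such a map factors through the projective cover of $U_h$, in which $\alpha_h\cdots\alpha_{h+3}$ generates a copy of $U_{h+4}$.

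The module $\Omega[9,4]$ has a submodule $U_1$ with quotient $[4,7]$, and $[4,7]$ is filtered by $S_4,U_5,S_4$. The triangle $\Omega[9,4]\to S_1\to U_9$ shows that $S_1$ is an iterated extension of five members of $\mathcal X$. Using the automorphism $\alpha_h\mapsto\alpha_{h+4}$, we get the same for $S_3$ and $S_5$. So $\mathcal X$ is a simple-minded system. Let $B$ be the algebra given by Theorem \ref{sms}. By Theorem \ref{closed} it is defined by a datum with
$$\iota'=(0\ 6)(2\ 8)(4\ 10)(1\ 3)(5\ 7)(9\ 11),\qquad\rho'=(0\ 5\ 6\ 3\ 4\ 9\ 10\ 7\ 8\ 1\ 2\ 11).$$
Renumbering $H$ along this cycle turns $(\iota',\rho')$ into $(\iota_1,\rho)$. Since $\sigma=\rho^8=(\rho')^8$, we have $d'\equiv8\pmod{12}$. The module $\alpha_{11}A=[0,8]$ is filtered by $S_0,U_1,S_0,S_1$, so it is an iterated extension of eight members of $\mathcal X$. The corresponding $B$-module has length $d'$, hence $d'\leq8$ and $d'=8$.
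\end{proof}

\begin{lem}\label{bands}
Let $N$ be a band module over $\bar A$. Suppose that $\topp N\simeq\topp\nu N$ and that every non-invertible map $N\to\nu^sN$, $s\in\ZZ$, is stably zero. Then $N$ has a Jordan block of size one and belongs to one of the two bands whose pieces have lengths $3$ and $1$ alternately.
\end{lem}

\begin{proof}
Let $N'$ be $\nu^sN$ or $\Omega\nu^sN$. We claim that every non-invertible map $f:N\to N'$ is zero on the socle and on the top. For $N'=\nu^sN$ this is clear. Let $N'=\Omega\nu^sN$. If $f$ is non-zero on a simple submodule $S$, then by Serre duality some composite $\nu^{s-1}N\to S\to N\to N'$ is stably non-zero. If $f$ has a non-zero composite with a map $N'\to S$, then some composite $N\to N'\to S\to\Omega\nu N$ is stably non-zero. Both contradict the hypothesis, which proves the claim. In particular the Jordan block has size one, since otherwise $N$ has a nilpotent endomorphism which is non-zero on the top.

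Unroll the band, and number its peaks by the even integers and its deeps by the odd integers. Write the length of the piece from $i$ to $i+1$ as $2+t_i$ if $i$ is a peak and as $2-t_i$ if $i$ is a deep, so that $t_i\in\{-1,0,1\}$. There is a sequence $g_i\in\ZZ/12$ with $g_{i+1}=g_i+t_i$ such that the arrows on the left and on the right of $i$ are $\alpha_{g_i+6},\alpha_{g_i}$ at a peak and $\alpha_{g_i+1},\alpha_{g_i+7}$ at a deep. The functor $\nu^{-1}$ adds $4$ to $g$. The functor $\Omega$ replaces each piece by its complement in a path of length four, so it adds $8$ to $g$ and exchanges peaks with deeps. Neither functor changes $t$.

Order the periodic sequences $R(i)=(t_i,t_{i+1},\dots)$ and $L(i)=(t_{i-1},t_{i-2},\dots)$ lexicographically. By periodicity, $R(i)=R(j)$ if and only if $L(i)=L(j)$. We show that
\begin{equation}\label{order}
R(i)>R(j)\iff L(i)>L(j)\qquad\text{whenever }g_i\equiv g_j\pmod 4 .
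\end{equation}
Otherwise we may assume $R(i)>R(j)$ and $L(i)<L(j)$. Choose $N'$ as above so that position $j$ of $N'$ has the same type and the same value of $g$ as position $i$ of $N$. Let $C$ be the maximal common substring through these positions. At its right end either a descending piece is longer in $N$ than in $N'$, or an ascending piece is shorter. In both cases $N$ leaves $C$ downwards and $N'$ leaves it upwards. The inequality $L(i)<L(j)$ gives the same at the left end. So there is a graph map $N\to M_C\to N'$ \cite{Kr}. It is not invertible, as it factors through a string module. Two different shifts of $t$ cannot agree on a whole period, so the common peaks and deeps in $C$ are pairwise distinct modulo the period. Any other peak of $N$ in $C$ is an endpoint of $C$ and is mapped into $\rad N'$, and $C$ contains no other deep of $N$. Hence the graph map is non-zero on the top if $i$ is a peak, and on the socle if $i$ is a deep. This contradicts the claim, and \eqref{order} follows.

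Since $\topp N$ is $\nu$-invariant, the values of $g$ at the peaks meet three classes $v,v+2,v+4$ modulo $6$. So a lift of $g$ to an integer sequence with steps $t_i$ takes two values differing by at least $4$. Therefore either every class modulo $4$ contains some $g_i$ with $t_i=1$, or every class contains some $g_i$ with $t_i=-1$.

Consider the first case. Call $i$ extremal if $R(i)$ is maximal among the $R(j)$ with $g_j\equiv g_i\pmod4$. If $i$ is extremal, then $t_i=1$, and $L(i)$ is maximal in its class by \eqref{order}. Then $L(i+1)=(1,L(i))$ is maximal in the next class, so $i+1$ is extremal. Hence $t_i=1$ for all $i$. This gives two bands, according to the parity of $g_0$. In the second case the same argument with minima gives $t_i=-1$ for all $i$, and we get the inverses of these bands.
\end{proof}

In the next proof we reduce a tilting complex modulo a normal element; compare the reductions modulo central elements in \cite{Eis}.

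\begin{thm}\label{example}
Over every algebraically closed field there are two connected selfinjective special biserial algebras, of dimension $96$ and with six simple modules, which are stably equivalent of Morita type but not derived equivalent.
\end{thm}

\begin{proof}
Take $A$ and $B$ from Lemma \ref{stable}, and suppose that $B=\End(T)$ for a tilting complex $T$ over $A$. Derived equivalences commute with Nakayama functors and $B$ is selfinjective, so $\nu T\simeq T$. In \eqref{nak} take $\varepsilon_h=1,1,-1,-1$ for $h\equiv0,1,2,3\pmod4$. The Nakayama automorphism of $A$ is then $\alpha_h\mapsto(-1)^h\alpha_{h+8}$. So $T$ is invariant under its square $\eta:\alpha_h\mapsto\alpha_{h+4}$.

Put $z=\sum_h\alpha_h\alpha_{h+1}\alpha_{h+2}\alpha_{h+3}$. Then $az=z\eta(a)$, $A=\Lambda/z^2\Lambda$ and $\bar A=\Lambda/z\Lambda$. The kernel of $A\to\bar A$ is the bimodule $\bar A$ twisted by $\eta^{-1}$. Hence for $\bar T=T\otimes_A\bar A$ there is a triangle $\bar T\to T\to\bar T$ in $D^b(A)$. Put
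$$n_i=\dim\Hom_{D^b(A)}(T,\bar T[i])=\dim\Hom_{D^b(\bar A)}(\bar T,\bar T[i]).$$
The long exact sequence gives $n_i\le n_{i+1}$ for $i>0$ and $n_i\le n_{i-1}$ for $i<0$. Thus $n_i=0$ for $i\ne0$. Since $\bar T$ generates the perfect complexes over $\bar A$, it is tilting. The same sequence shows that $C=\End(\bar T)$ is a quotient of $B$ of dimension $48$. The algebra $C$ is selfinjective with six simple modules, and there is a stable equivalence of Morita type $\Psi:\smod C\to\smod\bar A$.

By dimension, some arrow of $B$ has its image outside $\soc C$. If $\alpha_h$ is such an arrow, then $\alpha_h\alpha_{h+1}\ne0$ in $C$, so $\alpha_{h+1}$ is another one. Hence all arrows are non-zero in $C$. By Lemma \ref{recognition} and the dimension of $C$, we get $C\simeq A(H,\iota_1,\rho,4,c'')$ for some $c''$.

In the quiver of $C$ the even arrows form a hexagon with alternating orientation, with sources $\{0,2\},\{4,6\},\{8,10\}$. The odd arrows form another such hexagon, whose sources are the other three vertices. Let $M_\lambda$ and $M'_\lambda$, $\lambda\in\kk^*$, be the corresponding six-dimensional band modules. By \eqref{nak}, $\nu$ permutes the members of each family, and every non-zero map within a family is invertible. The family $\Omega M_\lambda$ has the same two properties in $\smod C$. The three families are distinguished by top and dimension, since $\topp M_\lambda\not\simeq\topp M'_\mu$ and $\dim\Omega M_\lambda=18$.

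Tensor an algebraic family of modules over $\kk^*$ with a bimodule which is projective on the left. The top of the result and the multiplicities of its projective summands are determined by ranks of matrices. So the top and the dimension of its non-projective part are constant for all but finitely many parameters. Apply this to $\Psi$ and to $\Psi\Omega$. In each of our three families almost all images under $\Psi$ have the same dimension, so almost all are band modules. Almost all have the same top, and this top is $\nu$-invariant because $\nu$ permutes the family. By Lemma \ref{bands}, almost all images lie in two one-parameter families of $\bar A$-modules.

One of these two families therefore contains infinitely many images from two of our three families. But top and dimension are constant on almost all of its images under $\Psi^{-1}$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

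\bibitem{Al} S. Al-Nofayan, Equivalences of derived categories for selfinjective algebras, J. Algebra 313 (2007).

\bibitem{Ant} M. Antipov, On invariants of stable equivalence of symmetric special biserial algebras, Zap. Nauchn. Sem. POMI 330 (2006), 5--28.

\bibitem{AZ1} M. Antipov, A. Zvonareva, On stably biserial algebras and the Auslander--Reiten conjecture for special biserial algebras, Zap. Nauchn. Sem. POMI 460 (2017), 5--34; arXiv:1711.05021.

\bibitem{AZ2} M. Antipov, A. Zvonareva, Brauer graph algebras are closed under derived equivalence, Math. Z. 301 (2022).

\bibitem{AIP} S. Ariki, K. Iijima, E. Park, Representation type of finite quiver Hecke algebras of type $A^{(1)}_\ell$ for arbitrary parameters, Int. Math. Res. Not. (2015).

\bibitem{ARS} M. Auslander, I. Reiten, S. Smal\o, Representation theory of Artin algebras, Cambridge University Press, 1995.

\bibitem{BR} M. C. R. Butler, C. M. Ringel, Auslander--Reiten sequences with few middle terms and applications to string algebras, Comm. Algebra 15 (1987).

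\bibitem{CKL} A. Chan, S. Koenig, Y. Liu, Simple-minded systems, configurations and mutations for representation-finite self-injective algebras, J. Pure Appl. Algebra 219 (2015).

\bibitem{CLLX} P. Chen, N. Li, Y. Liu, B. Xing, Brauer graph algebras are closed under stable equivalence of Morita type, arXiv:2608.14253.

\bibitem{Dug} A. Dugas, Stable auto-equivalences for local symmetric algebras, J. Algebra 449 (2016).

\bibitem{Eis} F. Eisele, Bijections of silting complexes and derived Picard groups, J. London Math. Soc. 106 (2022).

\bibitem{KL} S. Koenig, Y. Liu, Simple-minded systems in stable module categories, Q. J. Math. 63 (2012).

\bibitem{Kr} H. Krause, Maps between tree and band modules, J. Algebra 137 (1991).

\bibitem{Lau} O. A. Laudal, Noncommutative deformations of modules, Homology Homotopy Appl. 4 (2002), 357--396.

\bibitem{LP} Y. Lekili, A. Polishchuk, Derived equivalences of gentle algebras via Fukaya categories, Math. Ann. 376 (2020).

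\bibitem{LCLX} N. Li, P. Chen, Y. Liu, B. Xing, Classification of Brauer graph algebras under stable equivalence of Morita type, arXiv:2608.22715.

\bibitem{LL} N. Li, Y. Liu, Fractional Brauer configuration algebras I: definitions and examples, preprint, 2024.

\bibitem{MV} R. Mart\'inez-Villa, Properties that are left invariant under stable equivalence, Comm. Algebra 18 (1990).

\bibitem{OZ} S. Opper, A. Zvonareva, Derived equivalence classification of Brauer graph algebras, Adv. Math. 402 (2022).

\bibitem{Pog} Z. Pogorza\l{}y, Algebras stably equivalent to selfinjective special biserial algebras, Comm. Algebra 22 (1994).

\bibitem{Rei} I. Reiten, Stable equivalence of self-injective algebras, J. Algebra 40 (1976).

\bibitem{Ric1} J. Rickard, Derived equivalences as derived functors, J. London Math. Soc. 43 (1991).

\bibitem{Ric2} J. Rickard, Some recent advances in modular representation theory, in: Algebras and modules I, CMS Conf. Proc. 23, 1998.

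\bibitem{RR} J. Rickard, R. Rouquier, Stable categories and reconstruction, J. Algebra 475 (2017).

\bibitem{RiRo} C. M. Ringel, K. W. Roggenkamp, Diagrammatic methods in the representation theory of orders, J. Algebra 60 (1979).

\bibitem{SMS} Simple-minded systems over self-injective biserial algebras, preprint, arXiv:2612.34085.

\end{thebibliography}

\end{document}
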